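# The log 3 law and the convergence of the quasinormal mode expansion for Schwarzschild black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each fixed angular momentum we locate all but finitely many quasinormal frequencies of the Regge–Wheeler equation. In particular, we prove that for scalar and gravitational waves the real parts tend to $\pm(\log 3)/(8\pi M)$, and we prove the analogous law in every higher dimension. We also prove that Leaver's expansion of the Green function, as a sum over modes plus a branch cut integral, converges to the Green function after an explicit and sharp time. The proof applies the spatial inverse Laplace transform of Costin and Huang at the complex points of the tortoise plane where $r=0$.

## 1. Results

Set $2M=1$ and $x=r+\log(r-1)$ for $r>1$. Fix a spin $s\in\{0,1,2\}$ and an integer $\ell\ge s$, and put $\lambda=\ell(\ell+1)$. The Regge–Wheeler equation is
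$$\psi_{tt}-\psi_{xx}+V\psi=0,\qquad V=\Big(1-\frac1r\Big)\Big(\frac{\lambda}{r^2}+\frac{1-s^2}{r^3}\Big)>0 .$$
Substituting $\psi=e^{pt}u$, with $p=-i\omega$, gives
$$u''=(p^2+V)u. \tag{1}$$
For $\operatorname{Re}p>0$, let $f(x,p)\sim e^{-px}$ as $x\to+\infty$ and $h(x,p)\sim e^{px}$ as $x\to-\infty$ be the Jost solutions. Write $W(u,v)=uv'-u'v$ and $J(p)=W(f,h)$. The Laplace transform of the retarded Green function $G(t,x,x')$ is
$$\hat G(p,x,x')=\frac{f(x_>,p)\,h(x_<,p)}{J(p)},\qquad x_>=\max(x,x'),\quad x_<=\min(x,x').$$
The function $J$ continues holomorphically to $\mathbb C\setminus(-\infty,0]$. The *quasinormal frequencies* are the numbers $\omega=ip$, where $p$ is a zero of $J$ in this cut plane.

### Previous work

**Predictions.** Nollert [20] found numerically that the real parts of the highly damped frequencies have a limit; see also [1]. Hod [11] recognized the limit as $(\log3)/(8\pi M)$, and Kunstatter [12] conjectured the higher-dimensional version. Motl [15] and Motl–Neitzke [16] derived the law by matching approximate solutions. Corrections were computed in [14, 17], and for $s=1$ by Casals–Ottewill [5].

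Leaver [13] proposed decomposing $G$ into a mode sum, a branch cut integral and a contribution from large arcs. The convergence threshold $t=|x|+|x'|$ appears in [5] and is studied further in [2, 25, 26]. These works use formal asymptotics and numerics, without error bounds.

**Theorems.** Bachelot and Motet-Bachelot [3] proved meromorphic continuation to the cut plane; for Kerr see [8, 23]. Sá Barreto–Zworski [21] located modes of large $\ell$ in strips, and Hitrik–Zworski [10] did so in a small sector below the real $\omega$-axis. Stucker [23, 24] proved non-accumulation at zero and a Weyl law in such a sector. None of these results describes the regime $\operatorname{Im}\omega\to-\infty$ at fixed $\ell$.

In the time domain, the known theorems on Schwarzschild concern $t\to\infty$, as in Price's law [7, 9]. Convergent mode expansions are known for models such as the Pöschl–Teller potential [4].

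### What is new

The formulas below confirm the predictions above. To my knowledge, none of the three theorems has been proved before.

**Theorem 1.** With finitely many exceptions, the quasinormal frequencies are simple and form two sequences $\omega_n$ and $-\overline{\omega_n}$, $n\ge n_0$, with $\operatorname{Re}\omega_n>0$. For $s=0,2$,
$$4\pi\omega_n=\log 3-2\pi i\Big(n+\frac12\Big)+(1+i)\,\frac{\sqrt2\,\Gamma(1/4)^4\,(3\lambda+1-s^2)}{36\,\pi^{3/2}(s+1)\sqrt n}+O(n^{-1}).$$
For $s=1$,
$$\omega_n=-\frac{in}{2}-\frac{i\lambda^2}{2n}+\frac{(1-i)\sqrt\pi\,\lambda^3}{(2n)^{3/2}}+O(n^{-2}).$$

For $s=\ell=2$ this gives $\operatorname{Re}\omega_n\approx0.08742+0.4850\,n^{-1/2}$, in agreement with Nollert's numerical fit.

Let $\mathcal C$ be a contour that comes from $-\infty$ along the lower bank of the cut, circles $0$, and returns along the upper bank. We will see that $\hat G$ has at most finitely many poles on the banks. The contour makes small detours around these, and encloses no zero of $J$ off the cut.

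**Theorem 2.** For $t>|x|+|x'|$,
$$G(t,x,x')=\sum_{J(p_*)=0}\operatorname*{Res}_{p=p_*}\big(e^{pt}\hat G\big)+\frac1{2\pi i}\int_{\mathcal C}e^{pt}\hat G\,dp, \tag{2}$$
where the sum is over the zeros in the cut plane. The sum and the integral converge absolutely and locally uniformly.

The threshold is sharp. With $p_n=-i\omega_n$, for all real $t,x,x'$,
$$\lim_{n\to\infty}\frac1n\log\Big|\operatorname*{Res}_{p=p_n}\big(e^{pt}\hat G\big)\Big|=\frac{|x|+|x'|-t}{2}. \tag{3}$$
In particular, the terms of the sum are unbounded when $t<|x|+|x'|$.

Thus a solution with smooth data supported in $[-a,a]$ is exactly a mode sum plus a branch cut integral for $t>|x|+a$. If $xx'\le0$, then (2) holds at every time after the signal arrives.

**Theorem 3.** Consider scalar waves, or gravitational perturbations of tensor or vector type, on a Schwarzschild–Tangherlini black hole of dimension $D\ge5$ and Hawking temperature $T_H$. At fixed angular momentum, the quasinormal frequencies of large modulus are simple and form two sequences $\omega_n$ and $-\overline{\omega_n}$, with
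$$\omega_n/T_H=\log3-2\pi i(n+\tfrac12)+o(1).$$

No uniformity in $\ell$ is claimed.

### Method

To study $p\to0$ for inverse power potentials, Costin and Huang [6] take the inverse Laplace transform of the Jost solution in the *space* variable. This gives a convolution equation with symbol $q(q+2p)$, which they rescale by the frequency.

For potentials with an inverse-square bound, that equation yields a scale-invariant estimate. It therefore also controls $p\to\infty$. We apply it on four half-planes at the singularity $r=0$, and obtain an exact quantization condition in terms of a cross-ratio of the four solutions.

The idea of combining the Bessel behaviour at $r=0$ with the monodromy at the horizon is due to Motl and Neitzke [16]. Exact conditions in terms of Stokes multipliers go back to Sibuya and Voros [22].

## 2. The spatial transform

**Lemma 4.** Let $\mu$ be a locally finite complex measure on $(0,\infty)$ such that
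$$B(y):=\int e^{-qy}q^{-1}\,d|\mu|(q)<\infty\quad\text{for all }y>0 .$$
Put $U(y)=\int e^{-qy}d\mu(q)$ for $\operatorname{Re}y>0$. Let $Q=[0,\infty)$; if $\mu$ is carried by $\mathbb N=\{1,2,\dots\}$, we may take $Q=\mathbb N$.

Whenever $d=\operatorname{dist}(-2p,Q)>0$, the equation $u''=(p^2+U)u$ has a solution $e^{-py}w(y,p)$, holomorphic in $(y,p)$, with
$$|w-1|\le\exp\big(B(\operatorname{Re}y)/d\big)-1. \tag{4}$$

*Proof.* We need $w''-2pw'=Uw$. For $w=\int e^{-qy}d\phi(q)$ this reads $q(q+2p)\phi=\mu*\phi$. Take $\phi=\sum_{n\geq0}\phi_n$, where
$$\phi_0=\delta_0,\qquad \phi_{n+1}=\frac{\mu*\phi_n}{q(q+2p)}. \tag{5}$$
For $n\ge1$ the measure $\phi_n$ is carried by $Q$. Let $M_n(y)=\int e^{-qy}d|\phi_n|$. Since $q^{-1}e^{-qy}=\int_y^\infty e^{-qt}dt$,
$$M_{n+1}(y)\le d^{-1}\int_y^\infty(-B'(t))\,M_n(t)\,dt .$$
By induction $M_n\le (B/d)^n/n!$. Summing gives (4), and locally uniform convergence gives holomorphy. ∎

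We use the lemma in three cases.

**(a)** $U$ is holomorphic for $\operatorname{Re}y>0$, and $|U(y)|\le C\sum_j|y-y_j|^{-2}$ for finitely many $y_j$ with $\operatorname{Re}y_j\le0$. Laplace inversion along $\operatorname{Re}y=1/q$ gives $|d\mu/dq|\le Cq$. Hence $B(y)\le C/y$.

**(b)** $U=\sum_{n\ge1}v_ne^{-ny}$ with $|v_n|\le Cn$. Again $B(y)\le C/y$.

**(c)** $U=c_0y^{-2}+\kappa y^{-3/2}$. Here $d\mu=(c_0q+2\kappa\sqrt{q/\pi})\,dq$, and $w$ is entire in $(c_0,\kappa)$.

From now on $\xi$, $z$ and $p$ lie on the Riemann surface of the logarithm. Put
$$\Pi_\alpha=\{\xi:\ |\arg\xi-\alpha|<\pi/2\}.$$
Suppose Lemma 4 applies to $u''=(p^2+\mathcal V(\xi))u$ in the variable $y=e^{-i\alpha}\xi$. It then gives a solution
$$j_\alpha(\xi,p)=e^{-p\xi}w,\qquad \xi\in\Pi_\alpha,\quad|\arg p+\alpha|<\pi .$$

If the lemma applies for both $\alpha$ and $\alpha'$, with $|\alpha-\alpha'|\le\pi/2$, then
$$j_\alpha=j_{\alpha'}\quad\text{wherever both are defined.} \tag{6}$$
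To see this, take $\arg\xi=-\arg p=(\alpha+\alpha')/2$. Both solutions decay like $e^{-p\xi}$ on this ray, so their Wronskian vanishes and they coincide. Then continue in $p$. Here and below, asymptotics in sectors are differentiated using Cauchy's estimate.

Write $Y(z)=\sqrt{2z/\pi}\,K_\nu(z)$, where $K_\nu$ is the modified Bessel function.

**Lemma 5.** Assume $B(y)\le C/y$ for the half-plane $\Pi_\alpha$. Let $p$ run through a sequence with $\arg p+\alpha\to\theta\in(-\pi,\pi)$, and suppose that
$$p^{-2}\mathcal V(z/p)\to(\nu^2-\tfrac14)z^{-2}$$
locally uniformly on a simply connected domain containing $\Pi_\theta$. Then $j_\alpha(z/p,p)\to Y(z)$ locally uniformly on that domain.

*Proof.* Here $d\ge c|p|$, so (4) gives
$$|e^zj_\alpha(z/p,p)-1|\le\exp\Big(\frac{C}{\operatorname{Re}(ze^{-i(\arg p+\alpha)})}\Big)-1 .$$
This bound does not involve $|p|$, so the family is normal on $\Pi_\theta$.

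Any limit solves $u''=(1+(\nu^2-\frac14)z^{-2})u$ and is asymptotic to $e^{-z}$ on the ray $\arg z=\theta/2$. Since $e^{-z}$ decays on that ray, the limit is $Y$. Convergence on the larger domain follows from continuous dependence for linear ODEs. ∎

## 3. The potential in the complex plane

We have $dx/dr=r/(r-1)$. By the Schwarz–Christoffel formula, $x(r)$ maps the upper half-plane conformally onto the upper half-plane slit along $i\pi+(-\infty,0]$. The point $r=0$ goes to the tip of the slit, and $(0,1)$ goes to its lower side.

By reflection, $V$ is holomorphic on the simply connected domain
$$\Omega=\mathbb C\setminus\big(\pm i\pi+(-\infty,0]\big).$$
On the closed upper half of the $r$-plane, $(x-i\pi)^2V$ has finite limits at $r=0,1,\infty$. Hence
$$|V(x)|\le C\big(|x-i\pi|^{-2}+|x+i\pi|^{-2}\big)\quad\text{on }\Omega. \tag{7}$$

**Near the horizon.** On the half-strip $\operatorname{Re}x<0$, $|\operatorname{Im}x|<\pi$, the function $r(x)$ has the same boundary values on the two horizontal edges. It tends to $1$ as $\operatorname{Re}x\to-\infty$. So on the half-strip $V=v(e^x)$, where $v$ is holomorphic in the unit disc and $v(0)=0$.

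By (7), $|v(\zeta)|\le C|1+\zeta|^{-2}$. Cauchy's formula on $|\zeta|=e^{-1/n}$ then bounds the Taylor coefficients by $|v_n|\le Cn$. Thus $V$ continues from the half-strip to the periodic function
$$V_H(x)=\sum_{n\geq1} v_ne^{nx},\qquad \operatorname{Re}x<0 .$$
By case (b), $h$ is holomorphic for $2p\notin-\mathbb N$. As a solution with potential $V_H$ it satisfies
$$h(x-2\pi i,p)=e^{-2\pi ip}h(x,p). \tag{8}$$

**Near the singularity.** For small $r$ put $\xi=r+\log(1-r)$. This equals $x\mp i\pi$ when $\pm\operatorname{Im}r>0$. Then $r$ is a holomorphic function of $\rho=i\sqrt{2\xi}$, with $r=\rho-\rho^2/3+O(\rho^3)$. Substitution gives
$$V=-(1-s^2)\rho^{-4}-\Big(\lambda+\frac{1-s^2}3\Big)\rho^{-3}+O(\rho^{-2}).$$
For $s=1$ we have more precisely $V=-\lambda(1-r)r^{-3}=-\lambda\rho^{-3}+O(\rho^{-1})$. As a function of $\xi$, the potential is therefore
$$\mathcal V(\xi)=c_0\xi^{-2}+c_1\xi^{-3/2}+O(|\xi|^{\delta-2}), \tag{9}$$
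where
$$c_0=\frac{s^2-1}{4},\qquad c_1=-\frac{i}{2^{3/2}}\Big(\lambda+\frac{1-s^2}3\Big),\qquad \delta=\begin{cases}1,&s=0,2,\\ 3/2,&s=1.\end{cases}$$

This defines $\mathcal V$ for small $|\xi|$ and every $\arg\xi$. The ray $\arg\xi=-\pi$ corresponds to $r\in(0,1)$. Hence $\mathcal V$ continues to four half-planes:
$$\mathcal V(\xi)=\begin{cases}V(\xi+i\pi)&\text{on }\Pi_{\pi/2}\text{ and }\Pi_0,\\ V_H(\xi+i\pi)&\text{on }\Pi_{-\pi},\\ V(\xi-i\pi)&\text{on }\Pi_{-2\pi}.\end{cases}$$
The union of these half-planes with $\{|\xi|\text{ small}\}$ is simply connected, and we continue all solutions to it. On each half-plane, case (a) or (b) applies.

In particular $f(x,p)=e^{-i\pi p}j_0(x-i\pi,p)$. By (6), $j_{\pi/2}$ continues $f$ to $-3\pi/2<\arg p<\pi/2$. Using complex conjugation as well, $J$ and $\hat G$ are meromorphic for $|\arg p|<3\pi/2$.

Finally, $V\in L^1(\mathbb R)$. The usual Volterra equations on the real line therefore give
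$$f(x,\sigma)=e^{-\sigma x}\big(1+O(|\sigma|^{-1})\big),\quad h(x,\sigma)=e^{\sigma x}\big(1+O(|\sigma|^{-1})\big),\quad J(\sigma)=2\sigma+O(1), \tag{10}$$
uniformly for $x\in\mathbb R$, $\operatorname{Re}\sigma\ge0$ and $|\sigma|\ge1$.

## 4. An exact quantization condition

Write $p=\sigma e^{-i\pi}$, so that $\omega=-i\sigma$. Let $|\sigma|$ be large, with $-\pi/8\le\arg\sigma\le\pi/2$. The range $0<\arg\sigma<\pi/2$ is the third quadrant of the $p$-plane, and $\arg\sigma=0$ is the lower bank of the cut. Put
$$E=e^{2\pi i\sigma},\qquad \nu=s/2,\qquad T_0=-2i\cos\pi\nu .$$

For $k=1,0,-1,-2$ define
$$F_k(\xi)=j_{\alpha_k}(\xi,\sigma e^{-ik\pi}),\qquad \alpha_1=\pi/2,\quad \alpha_k=k\pi\ \ (k\le0).$$
By (9) and Lemma 5, as $|\sigma|\to\infty$,
$$F_k(z/\sigma)\to Y_k(z):=Y(ze^{-ik\pi}), \tag{11}$$
locally uniformly in $z$ and uniformly in $\arg\sigma$.

The formula $K_\nu(ze^{i\pi})+K_\nu(ze^{-i\pi})=2\cos(\pi\nu)K_\nu(z)$ and the asymptotics of $K_\nu$ [19] give
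$$Y_{k+1}=Y_{k-1}+T_0Y_k,\qquad W(Y_k,Y_{k\pm1})=2(-1)^k. \tag{12}$$

**Proposition 6.** There are holomorphic functions $\gamma(\sigma)\to1$ and $S_0(\sigma),S_{-1}(\sigma)\to T_0$ such that
$$F_1=\gamma\,(F_{-1}+S_0F_0),\qquad F_0=F_{-2}+S_{-1}F_{-1}. \tag{13}$$
Put $X=S_0S_{-1}$, $\Delta=1-E^2(1+X)$, and
$$\tilde f=h(\cdot,\sigma)+ES_0\,f(\cdot,\sigma),\qquad \tilde h=(1-E^2)f(\cdot,\sigma)+ES_{-1}\,h(\cdot,\sigma).$$
Then
$$J(\sigma e^{-i\pi})=-\frac{2\sigma\gamma\,\Delta}{1-E^2},\qquad \hat G(\sigma e^{-i\pi},x,x')=-\frac{\tilde f(x_>)\,\tilde h(x_<)}{J(\sigma)\,\Delta}. \tag{14}$$

*Proof.* By (11) and (12), $F_0$ and $F_{-1}$ are independent for large $|\sigma|$. This gives the first relation in (13), together with the limits of $\gamma$ and $S_0$.

Assume $2\sigma\notin\mathbb Z$ and put $h_\pm=h(\cdot,\pm\sigma)$. Since $W(h_-,h_+)=2\sigma$, on the half-strip we have
$$f(\cdot,\sigma)=ah_-+bh_+,\qquad a=J(\sigma)/(2\sigma)\neq0 .$$
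Use this formula to continue $f(\cdot,\sigma)$ to $\operatorname{Re}x<0$ as a solution with potential $V_H$.

Let $\xi\in\Pi_{-\pi}$ and $x=\xi+i\pi$. The solution $F_0$ enters $\Pi_{-\pi}$ through the half-strip below $i\pi$, and $F_{-2}$ enters through the half-strip above $-i\pi$. Hence
$$F_0=e^{i\pi\sigma}f(x,\sigma),\qquad F_{-1}=e^{-i\pi\sigma}h_+(x),\qquad F_{-2}=e^{-i\pi\sigma}f(x-2\pi i,\sigma).$$
By (8), $f(x-2\pi i,\sigma)=aEh_-(x)+bE^{-1}h_+(x)$. Therefore
$$F_0-F_{-2}=b(E-E^{-1})F_{-1}.$$
This is the second relation in (13), with $S_{-1}=b(E-E^{-1})$. It extends to $2\sigma\in\mathbb Z$ by continuity, and $S_{-1}\to T_0$ by (11) and (12).

It follows that
$$\tilde h=(1-E^2)(f-bh_+)=a(1-E^2)\,h(\cdot,-\sigma),\qquad f(\cdot,\sigma e^{-i\pi})=e^{i\pi\sigma}F_1=\gamma\tilde f .$$
Directly from the definitions, $W(\tilde f,\tilde h)=-J(\sigma)\Delta$. These three identities give (14). ∎

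Replacing $\gamma$ and $X$ by their limits in (14) gives the transmission coefficient predicted in [18].

### Zeros of $\Delta$

We have $\Delta=0$ exactly when
$$e^{4\pi\omega}=e^{-4\pi i\sigma}=1+X(\sigma). \tag{15}$$
The right side tends to
$$L=1-4\cos^2\frac{\pi s}2=\begin{cases}-3,&s=0,2,\\ 1,&s=1.\end{cases}$$
Since $L\ne0$, all large zeros approach the solutions of $e^{-4\pi i\sigma}=L$. By Rouché's theorem there is exactly one zero near each large solution, and it is simple. So the large zeros are
$$\sigma_n=\frac n2+\frac14+\frac{i\log3}{4\pi}+o(1)\quad(s=0,2),\qquad \sigma_n=\frac n2+o(1)\quad(s=1). \tag{16}$$

For $s=0,2$ this already proves the log 3 law. For $s=1$ we need further terms, even to decide on which side of the cut the zeros lie.

## 5. The next terms

Write $W_{a,b}=W(F_a,F_b)$. By (13),
$$X=\frac{W_{1,-1}\,W_{-2,0}}{W_{0,1}\,W_{-2,-1}}. \tag{17}$$
This cross-ratio is unchanged when any $F_k$ is multiplied by a constant, or when the variable is rescaled.

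We compare with the model equation
$$\Phi''=\big(1+(\nu^2-\tfrac14)z^{-2}+\kappa z^{-3/2}\big)\Phi .$$
Case (c) provides solutions $\Phi_k=j_{k\pi}(\cdot,e^{-ik\pi})$, entire in $(\nu,\kappa)$. They satisfy
$$\Phi_k(z;\kappa)=\Phi_0(ze^{-ik\pi};i^k\kappa),\qquad \Phi_k(z;0)=Y_k(z).$$
By (6), $\Phi_k\sim\exp(-(-1)^kz)$ in closed subsectors of $|\arg z-k\pi|<\pi$. Hence $W(\Phi_k,\Phi_{k\pm1})=2(-1)^k$, and so
$$\Phi_{k+1}=\Phi_{k-1}+T(i^k\kappa)\,\Phi_k$$
for a function $T$ that is entire in $(\nu,\kappa)$, with $T(0)=T_0$. The cross-ratio (17) of the $\Phi_k$ is
$$X_*(\kappa)=T(\kappa)\,T(-i\kappa).$$

**Lemma 7.** Let $\nu=s/2$, $|\arg\sigma|\le\pi/8$ and $\kappa=c_1\sigma^{-1/2}$. Then $X(\sigma)-X_*(\kappa)$ is $O(|\sigma|^{-1})$ for $s=0,2$, and $O(|\sigma|^{-2})$ for $s=1$.

*Proof.* Let $\beta_1=3\pi/4$, and $\beta_k=k\pi$ for $k\le0$. On the ray $\arg\xi=\beta_k$ we have $\mathcal V=O(|\xi|^{-2})$, so (9) holds on the whole ray. In the variable $z=\sigma\xi$, the true and model potentials therefore differ there by $O(|\sigma|^{-\delta}|z|^{\delta-2})$.

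On this ray $|\arg z-k\pi|\le3\pi/8$. By (4), for $|z|\geq1$ both $F_k(z/\sigma)$ and $\Phi_k(z)$ are $O(e^{-c|z|})$, uniformly in $\sigma$. The derivative of their Wronskian is their product times the difference of the potentials. Integrating from infinity shows that the Wronskian is $O(|\sigma|^{-\delta})$ at the point of the ray with $|z|=1$.

At that point both sets of Cauchy data approach the nonzero data of $Y_k$. So the data of $F_k(z/\sigma)$ equal those of $N_k\Phi_k$ up to $O(|\sigma|^{-\delta})$, for some $N_k\to1$. This remains true after transport along $|z|=1$ to $z=1$, because the potentials differ by $O(|\sigma|^{-\delta})$ on that arc.

Now evaluate (17) at $z=1$. The factors $N_k$ cancel and the denominators stay away from zero, so the error is $O(|\sigma|^{-\delta})$. For $s=1$ we have $T_0=0$, so both Wronskians in the numerator are $O(|\sigma|^{-1/2})$. The error is then $O(|\sigma|^{-\delta-1/2})=O(|\sigma|^{-2})$. ∎

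**Lemma 8.** For all $\nu$, with removable singularities filled in,
$$X_*'(0)=\frac{2(1-i)}{(2\pi)^{3/2}}\cos(\pi\nu)\cos(2\pi\nu)\,\Gamma(\tfrac14)^2\,\Gamma(\tfrac14+\nu)\,\Gamma(\tfrac14-\nu). \tag{18}$$
For $\nu=1/2$,
$$X_*(\kappa)=8\pi i\kappa^2\big(1-(1-i)\sqrt{2\pi}\,\kappa\big)+O(\kappa^4). \tag{19}$$

*Proof of (18).* By analyticity we may assume $0<\nu<1/4$. Put $\eta_k=W(Y_k,\partial_\kappa\Phi_k|_{\kappa=0})$. Then $\eta_k'=z^{-3/2}Y_k^2$, and $\eta_k\to0$ at infinity along $\arg z=k\pi$. Since $Y_k=O(|z|^{1/2-\nu})$ near $0$,
$$\lim_{z\to0}\eta_k=-(-i)^kI,\qquad I=\int_0^\infty z^{-3/2}Y^2\,dz=\frac{\Gamma(\frac14)^2\,\Gamma(\frac14+\nu)\,\Gamma(\frac14-\nu)}{(2\pi)^{3/2}} .$$
The value of $I$ is the standard Mellin transform of $K_\nu^2$ [19].

In this calculation let $W_{a,b}=W(Y_a,Y_b)$. Differentiate the logarithm of the cross-ratio in $\kappa$, using the identity
$$\frac{W(v,Y_b)}{W_{a,b}}-\frac{W(v,Y_c)}{W_{a,c}}=\frac{W(Y_a,v)\,W_{c,b}}{W_{a,b}\,W_{a,c}}$$
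with $v=\partial_\kappa\Phi_a$. By (12),
$$W_{0,\pm1}=W_{-2,-1}=2,\qquad W_{1,-1}=W_{-2,0}=2T_0,\qquad W_{-2,1}=2(1+T_0^2).$$
We obtain
$$X_*'(0)=\frac{T_0}2\Big[(1+T_0^2)(\eta_0+\eta_{-1})-\eta_1-\eta_{-2}\Big].$$
Letting $z\to0$ gives $X_*'(0)=-\frac12T_0(2+T_0^2)(1+i)I$. Since $2+T_0^2=-2\cos2\pi\nu$, this is (18).

*Proof of (19).* For $\nu=1/2$, the recursion (5) is the Taylor expansion in $\kappa$. Since
$$\int_0^q\sqrt{\frac{q-u}{u}}\,\frac{du}{u+2}=\pi\big(\sqrt{1+q/2}-1\big),$$
we have, modulo $\kappa^3$,
$$\Phi_0=e^{-z}\Big(1+\int_0^\infty e^{-qz}\,\frac{2\kappa\sqrt{q/\pi}+4\kappa^2(\sqrt{1+q/2}-1)}{q(q+2)}\,dq\Big).$$
To continue this to $ze^{\mp i\pi}$, rotate the ray of integration and put $q=e^{\pm i\pi}\tau$. Replacing $\kappa$ by $\pm i\kappa$, we get for $z>0$, small $\epsilon>0$, and modulo $\kappa^3$,
$$\Phi_{\pm1}=e^{z}\Big(1+\int_0^{\infty e^{\mp i\epsilon}}e^{-\tau z}\,\frac{2\kappa\sqrt{\tau/\pi}-4\kappa^2+4\kappa^2\sqrt{1-\tau/2}}{\tau(\tau-2)}\,d\tau\Big).$$

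The difference $\Phi_1-\Phi_{-1}=T\Phi_0$ is thus a counterclockwise integral around $[2,\infty)$. The term containing $\sqrt{1-\tau/2}$ contributes $O(z^{-1/2}e^{-z})$. The other terms contribute the residue at $\tau=2$.

Compare coefficients of $\kappa$ and $\kappa^2$, and let $z\to+\infty$. This gives
$$T=i\pi\big(2\sqrt{2/\pi}\,\kappa-4\kappa^2\big)+O(\kappa^3)=2i\sqrt{2\pi}\,\kappa\,(1-\sqrt{2\pi}\,\kappa)+O(\kappa^3),$$
and (19) follows. ∎

Combine the two lemmas, using $\Gamma(\frac54)\Gamma(-\frac34)=-\frac13\Gamma(\frac14)^2$. For $|\arg\sigma|\le\pi/8$ we obtain
$$1+X=-3\Big(1+(1+i)\frac{\Gamma(1/4)^4(3\lambda+1-s^2)}{36\pi^{3/2}(s+1)\sqrt\sigma}+O(|\sigma|^{-1})\Big)\qquad(s=0,2), \tag{20}$$
$$X=-\frac{i\pi\lambda^2}{\sigma}+\frac{(1-i)\pi^{3/2}\lambda^3}{2\sigma^{3/2}}+O(|\sigma|^{-2})\qquad(s=1). \tag{21}$$

## 6. Proof of Theorem 1

The zeros of $J$ are symmetric under conjugation, so we may take $-\pi\le\arg p\le0$.

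**Right half-plane.** There are no zeros with $\operatorname{Re}p>0$, because $-\partial_x^2+V\ge0$. For imaginary $p\ne0$ we have $W(f,\bar f)=2p=-W(h,\bar h)$, so $f$ and $h$ are not proportional.

**Large frequencies.** Insert (16), (20) and (21) into (15) and take logarithms. This gives the stated expansions of $\omega_n=-i\sigma_n$. In all three cases $\operatorname{Im}\sigma_n=\operatorname{Re}\omega_n>0$ for large $n$.

For $\operatorname{Im}\sigma>0$ we have $E^2\ne1$. So by (14) the points $p_n=-\sigma_n$ are exactly the large zeros of $J$ in the third quadrant, and they are simple.

**Intermediate frequencies.** The function $J$ is meromorphic for $|\arg p|<3\pi/2$. It therefore has finitely many zeros in each set $\{\epsilon\le|p|\le R,\ |\arg p|\le\pi\}$.

**Small frequencies.** It remains to show that $J\neq0$ for small $p\ne0$, up to and including the bank. Compare [23]; we give a direct proof.

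For a solution $u$ of (1) and $y>0$, put
$$g_u(y)=\ell+y\,\partial_y\log u(i\pi+iy).$$
Then
$$yg_u'=(2\ell+1)g_u-g_u^2+e(y),\qquad e(y)=-y^2\big(p^2+V(i\pi+iy)\big)-\lambda. \tag{22}$$

At $p=0$, equation (1) reads $r(r-1)u_{rr}+u_r=(\lambda+(1-s^2)/r)u$. It has a polynomial solution $\sum_{j=s+1}^{\ell+1}a_jr^j$ of degree $\ell+1$, given by
$$(j^2-s^2)a_{j+1}=(j(j-1)-\lambda)a_j .$$
Both exponents at $r=1$ are zero, so $h(\cdot,0)$ is a multiple of this polynomial. Hence $g_{h(\cdot,0)}(y)\to2\ell+1$ as $y\to\infty$.

Also $\xi^2\mathcal V(\xi)\to\lambda$ at infinity in closed subsectors of $\Pi_{\pi/2}$. We can therefore fix $y_0$ such that:

- $|y^2V(i\pi+iy)+\lambda|<1/8$ for all $y\ge y_0$;
- $|g_h(y_0)|>3/4$ for all small $p$.

Now apply Lemma 5 on $\Pi_{\pi/2}$ with $p\to0$ and $\nu=\ell+\frac12$. For this $\nu$ we have $zY'/Y\to-\ell$ as $z\to0$. So there is $\epsilon\in(0,1/4)$ such that $|g_f(\epsilon/|p|)|<1/2$ for all small $p$.

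On $[y_0,\epsilon/|p|]$ we have $|e(y)|<1/4$. At any point of this interval where $|g_f|=1/2$, equation (22) gives
$$\operatorname{Re}(\overline{g_f}\,yg_f')\ge\tfrac14-\tfrac18-\tfrac12|e(y)|>0 .$$
Thus $g_f$ cannot leave the disc $|g|\le1/2$ as $y$ decreases. Hence $g_f(y_0)\neq g_h(y_0)$, and $J(p)\ne0$. ∎

## 7. Proof of Theorem 2

Put $t_0=|x|+|x'|$. For $0\le\arg\sigma\le\pi/2$ we have $|E|\le1$. So (10) and (14) give, for large $|\sigma|$,
$$|\hat G(\sigma e^{-i\pi},x,x')|\le\frac{C\,e^{t_0\operatorname{Re}\sigma}}{|\sigma|\,|\Delta(\sigma)|}. \tag{23}$$
Conjugation gives the same estimate in the second quadrant of the $p$-plane.

**The banks.** For real $\sigma$ we have $|\Delta|\ge\big||1+X|-1\big|$. For $s=0,2$ the right side tends to $2$. For $s=1$, (21) gives
$$|1+X|^2=1+\pi^{3/2}\lambda^3\sigma^{-3/2}+O(\sigma^{-2}).$$
In every case $|\Delta|\ge c\,\sigma^{-3/2}$ for large real $\sigma$.

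Together with Section 6, this shows that $\hat G$ has at most finitely many poles on the banks, so $\mathcal C$ exists. By (23), the integral over $\mathcal C$ converges absolutely and locally uniformly for $t>t_0$.

**The arcs.** In the closed quadrant, $\Delta=1-LE^2+o(1)$. The function $1-LE^2$ has period $\frac12$ and tends to $1$ as $\operatorname{Im}\sigma\to+\infty$. Its zeros lie on one horizontal line and have real parts in $\frac14\mathbb Z$. Hence $|\Delta|\ge c>0$ on the arcs $|\sigma|=R_N:=\frac N2+\frac18$, for large integers $N$.

For $t>t_0$, (23) bounds the integral of $|e^{pt}\hat G|$ over each such quarter circle by
$$C\int_0^{\pi/2}e^{-(t-t_0)R_N\cos\varphi}\,d\varphi\longrightarrow0 .$$

**The identity.** Since $V$ is smooth and bounded, $G$ is exponentially bounded in $t$ and smooth inside the light cone. For large $c$ and $t>|x-x'|$, Laplace inversion therefore gives
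$$G=\lim_{N\to\infty}\frac1{2\pi i}\int_{c-iR_N}^{c+iR_N}e^{pt}\hat G\,dp .$$
Close the contour using the segments from $c\pm iR_N$ to $\pm iR_N$, the two quarter circles, and the part of $\mathcal C$ in $|p|\le R_N$. By (10) the segments contribute $O(1/R_N)$. The residue theorem now gives (2), with the sum ordered by modulus.

**The residues.** At $\sigma_n$ we have $1-E^2=E^2S_0S_{-1}$, so $\tilde h=ES_{-1}\tilde f$. Cauchy's estimate gives $X'(\sigma_n)\to0$, so $\Delta'(\sigma_n)\to-4\pi i$. By (10) and (14),
$$\operatorname*{Res}_{p=p_n}\hat G=\frac{iES_{-1}}{8\pi\sigma_n}\,\tilde f(x)\,\tilde f(x')\,(1+o(1)), \tag{24}$$
where
$$\tilde f(x)=e^{\sigma_nx}(1+o(1))+ES_0\,e^{-\sigma_nx}(1+o(1)).$$
Thus the $n$th term of (2) is $O(n^{-1}e^{-(t-t_0)\operatorname{Re}\sigma_n})$. This proves absolute and locally uniform convergence for $t>t_0$.

For the lower bound, note that $|E|\to|L|^{-1/2}$. The multipliers $S_0$ and $S_{-1}$ are bounded, and $|S_0S_{-1}|\ge c/n$ by (20) and (21). So each multiplier has modulus at least $c/n$.

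For $x>0$ the first term of $\tilde f(x)$ dominates, and for $x<0$ the second does. For $x=0$ the two terms cannot cancel, because $|ES_0|$ tends to $2/\sqrt3$ or to $0$. In all cases $n^{-1}\log|\tilde f(x)|\to|x|/2$. With (24) and $\operatorname{Re}\sigma_n\sim n/2$, this proves (3). ∎

## 8. Proof of Theorem 3

Let $m=D-3\ge2$. Take horizon radius $1$ and put $A=1-r^{-m}$, so that $T_H=m/(4\pi)$. The master potentials are (see [16])
$$V=A\Big(\frac{(\ell+m/2)^2-1/4}{r^2}+\frac{(1-s^2)(m+1)^2}{4r^{m+2}}\Big),$$
with $s=0$ for scalar waves and tensor perturbations, and $s=2$ for vector perturbations.

Use the coordinate $dx=m\,dr/A$. The equation becomes $u''=(p^2+V/m^2)u$ with $p=-i\omega/m$, so that $4\pi ip=\omega/T_H$. We check the geometric facts used in Section 4.

Choose the real additive constant in $x$ so that $x(0)=i\pi$ when $r=0$ is approached from the sector $0<\arg r<\pi/m$. The Schwarz–Christoffel formula in the variable $r^m$ shows that this sector is mapped conformally onto
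$$\{x:\ \operatorname{Im}x>0,\ -\pi<\arg(x-i\pi)<\pi/m\}.$$
The interval $(0,1)$ again goes to $i\pi+(-\infty,0)$.

Reflect the part of this region with $\operatorname{Re}x>0$ repeatedly in its unbounded edges. The $2m$ copies tile the exterior of the regular $m$-gon $P$ with centre $-\pi\cot(\pi/m)$ and side $[-i\pi,i\pi]$. For $m=2$, $P$ is just that segment.

Rotation by $2\pi/m$ about the centre multiplies $r$ by $e^{2\pi i/m}$, so $r(x)$ is single-valued and holomorphic outside $P$. It tends to $0$ only at the vertices $x_j$, and $r\sim x/m$ at infinity.

Near $r=0$ we have $\xi=x-i\pi\sim-\frac m{m+1}r^{m+1}$, and $r$ is holomorphic in $\xi^{1/(m+1)}$. Consequently
$$\xi^2\,V/m^2\to(s^2-1)/4\qquad(\xi\to0).$$
It follows that $|V|\le C\sum_j|x-x_j|^{-2}$ outside $P$, and that (7) holds on the half-strip. The construction of $V_H$ and the identity (8) are unchanged.

The half-planes $i\pi+\Pi_0$ and $i\pi+\Pi_{\pi/m}$ do not meet $P$. So case (a) or (b) applies on each of $\Pi_{\pi/m}$, $\Pi_0$, $\Pi_{-\pi}$ and $\Pi_{-2\pi}$.

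Section 4 now applies with $\alpha_1=\pi/m$ and $-\pi/(2m)\le\arg\sigma\le\pi/2$. Indeed, in this range $|\arg(\sigma e^{-i\pi})+\alpha_1|\le\pi-\pi/(2m)$, as Lemma 5 requires, and Section 4 used only the leading term of (9).

Thus (14) and (16) hold, and they describe all large zeros of $J$ with $\operatorname{Re}p<0$. By (10) there are no large zeros with $\operatorname{Re}p\ge0$. Since $\omega_n/T_H=-4\pi i\sigma_n$, the theorem follows. ∎

## References

1. N. Andersson, On the asymptotic distribution of quasinormal-mode frequencies for Schwarzschild black holes, *Class. Quantum Grav.* 10 (1993), L61.
2. P. Arnaudo, J. Carballo, B. Withers, Beyond quasinormal modes: a complete mode decomposition of black hole perturbations, arXiv:2510.18956.
3. A. Bachelot, A. Motet-Bachelot, Les résonances d'un trou noir de Schwarzschild, *Ann. Inst. H. Poincaré Phys. Théor.* 59 (1993), 3–68.
4. H. Beyer, On the completeness of the quasinormal modes of the Pöschl–Teller potential, arXiv:gr-qc/9803034.
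5. M. Casals, A. Ottewill, The branch cut and quasi-normal modes at large imaginary frequency in Schwarzschild space-time, *Phys. Rev. D* 86 (2012), 024021.
6. O. Costin, M. Huang, Decay estimates for one-dimensional wave equations with inverse power potentials, arXiv preprint (2012).
7. R. Donninger, W. Schlag, A. Soffer, A proof of Price's law on Schwarzschild black hole manifolds for all angular momenta, arXiv:0908.4292.
8. D. Gajic, C. Warnick, Quasinormal modes on Kerr spacetimes, arXiv:2407.04098.
9. P. Hintz, A sharp version of Price's law for wave decay on asymptotically flat spacetimes, arXiv:2004.01664.
10. M. Hitrik, M. Zworski, Overdamped QNM for Schwarzschild black holes, arXiv:2406.15924.
11. S. Hod, Bohr's correspondence principle and the area spectrum of quantum black holes, *Phys. Rev. Lett.* 81 (1998), 4293.
12. G. Kunstatter, $d$-dimensional black hole entropy spectrum from quasinormal modes, *Phys. Rev. Lett.* 90 (2003), 161301.
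13. E. Leaver, Spectral decomposition of the perturbation response of the Schwarzschild geometry, *Phys. Rev. D* 34 (1986), 384.
14. A. Maassen van den Brink, WKB analysis of the Regge–Wheeler equation down in the frequency plane, *J. Math. Phys.* 45 (2004), 327.
15. L. Motl, An analytical computation of asymptotic Schwarzschild quasinormal frequencies, arXiv:gr-qc/0212096.
16. L. Motl, A. Neitzke, Asymptotic black hole quasinormal frequencies, arXiv:hep-th/0301173.
17. S. Musiri, G. Siopsis, Perturbative calculation of quasi-normal modes of Schwarzschild black holes, arXiv:hep-th/0308168.
18. A. Neitzke, Greybody factors at large imaginary frequencies, arXiv:hep-th/0304080.
19. *NIST Digital Library of Mathematical Functions*, §§10.34 and 10.40; I. Gradshteyn, I. Ryzhik, *Table of Integrals, Series, and Products*, formula 6.576.4.
20. H.-P. Nollert, Quasinormal modes of Schwarzschild black holes: the determination of quasinormal frequencies with very large imaginary parts, *Phys. Rev. D* 47 (1993), 5253.
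21. A. Sá Barreto, M. Zworski, Distribution of resonances for spherical black holes, *Math. Res. Lett.* 4 (1997), 103–121.
22. Y. Sibuya, *Global Theory of a Second Order Linear Ordinary Differential Equation with a Polynomial Coefficient*, North-Holland, 1975; A. Voros, The return of the quartic oscillator, *Ann. Inst. H. Poincaré A* 39 (1983), 211–338.
23. T. Stucker, Quasinormal modes for the Kerr black hole, arXiv:2407.04612.
24. T. Stucker, Semiclassical estimates near threshold energies and resonance counting on Schwarzschild black holes, arXiv:2607.15145.
25. *Bouncing singularities in Schwarzschild: a geometric origin of the QNM convergence region*, arXiv:2605.16489.
26. *Dynamical quasinormal mode excitation II: propagation and convergence in Schwarzschild*, arXiv:2605.16492.
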